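\documentclass[11pt,leqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.3cm,right=2.3cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheoremstyle{Br}{}{}{\itshape}{}{\bfseries}{.}{5pt}
{\thmname{#1}\thmnumber{ #2}\thmnote{ [#3]}}
\theoremstyle{Br}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp reverse isoperimetric inequalities in Gauss space}
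\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest Gauss perimeter of a convex subset of $\rn$ is shown to equal
$(\kappa+o(1))n^{1/4}$, where $\kappa\approx0.3126$ is given by an explicit
one-dimensional formula. This settles the reverse isoperimetric problem of Ball
and Nazarov to leading order. The sharp constant in Nazarov's bound for polyhedra
with a given number of facets is also found. Both results stem from a
dimension-free reverse isoperimetric inequality with profile $s\log\frac1s$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\gamma_n$ be the standard Gauss measure on $\rn$, with density
$\varphi_n(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$. The Gauss perimeter of a convex set
$K\subset\rn$, always assumed closed and with nonempty interior, is
\begin{equation*}
 P(K)=\int_{\partial K}\varphi_n\dd\mathcal H^{n-1}.
\end{equation*}
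The Gaussian isoperimetric inequality gives the optimal lower bound for $P(K)$ in
terms of $\gamma_n(K)$. This paper is about the opposite question, that of the size of
\begin{equation*}
 \Gamma_n=\sup\{P(K):K\subset\rn\text{ is convex}\}.
\end{equation*}
Besides its geometric interest, $\Gamma_n$ enters the multivariate Berry--Esseen
theorem \cite{Ben,Rai} and bounds for the complexity of learning convex sets
\cite{KOS}.

Ball \cite{Bal} proved that
\begin{equation}\label{ball}
 \Gamma_n\le4n^{1/4}.
\end{equation}
Nazarov \cite{Naz} showed, by means of random polytopes, that the exponent is
correct, and that $0.28\le n^{-1/4}\Gamma_n\le0.64$ for large $n$. Rai\v c
\cite{Rai} lowered the upper constant to $0.59$. The random construction was
revisited by Nadimpalli and Pascale \cite{NP}, and a finer analysis of it led
Ivanisvili and Xie \cite{IX} to a lower constant slightly above $0.3125$. These
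are the best estimates known to us. They leave a gap of a factor of almost two,
and do not tell whether $n^{-1/4}\Gamma_n$ converges.

We prove that it does, and identify the limit. Set
\begin{equation*}
 g(z)=e^{z-e^z}\qquad\text{and}\qquad\omega(w)=\frac1{\sqrt\pi}e^{-w^2},
\end{equation*}
and define
\begin{equation}\label{kappa}
 \kappa=\sup_{m>0,\ c\in\R}\ \sqrt m\int_\R g(z)\,\omega(mz+c)\dd z .
\end{equation}

\begin{theorem}[Convex sets]\label{T:convex}
One has that
\begin{equation*}
 \lim_{n\to\infty}\frac{\Gamma_n}{n^{1/4}}=\kappa .
\end{equation*}
The limit is the same if only sets symmetric about the origin are admitted.
\end{theorem}

Numerical quadrature gives $\kappa\approx0.3126$, with $m$ close to $2/3$ and $c$
close to $1/6$. No numerical computation is used in our proofs. The new part of
Theorem~\ref{T:convex} is the upper bound. It says that Nazarov's random
polytopes, with well chosen parameters, are asymptotically optimal among all
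convex sets.

A companion problem arises when the number of facets is prescribed instead of the
dimension. An inequality of Nazarov, recorded in \cite{KOS}, states that
$P(K)\le\sqrt{2\log k}+2$ if $K$ is an intersection of $k$ half-spaces. It is a
standard anti-concentration tool in high-dimensional statistics \cite{CCK}, and
its order of growth is optimal; see \cite{Liv} for other measures. We obtain its
sharp asymptotic form, for each value of the measure of $K$. Let
\begin{equation*}
 J(s)=s\log\frac1s\quad\text{for $s\in(0,1]$,}\qquad J(0)=0 .
\end{equation*}

\begin{theorem}[Polyhedra with $k$ facets]\label{T:facets}
There exists a sequence $\eps_k\to0$ such that
\begin{equation}\label{facets}
 P(K)\le\sqrt{2\log k}\,\bigl(J(\gamma_n(K))+\eps_k\bigr)
\end{equation}
for every $n\ge1$, $k\ge2$, and every intersection $K$ of at most $k$ half-spaces
in $\rn$. The function $J$ cannot be lowered at any point of $(0,1)$. In
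particular, the supremum of $P(K)$ over all such $n$ and $K$ equals
$(e^{-1}+o(1))\sqrt{2\log k}$ as $k\to\infty$.
\end{theorem}

Our argument has a loose parallel in the work of Cianchi, Musil and Pick \cite{CMP} on Moser
inequalities in Gauss space. There, the isoperimetric inequality, applied to level
sets, and a sharp H\"older inequality reduce a best constant problem in $\rn$ to a
dimension-free problem for a rearrangement, which is a function of one variable.
The tool of \cite{CMP} for this reduction is Ehrhard symmetrization. Since it
decreases perimeters, it cannot serve here. We
use an upper estimate, Theorem~\ref{T:reverse},
in which $J$ plays the role of the isoperimetric function. Combined with the
Cauchy--Schwarz inequality, it bounds the perimeter by a functional of the
rearranged Minkowski functional of $K$. The resulting one-dimensional problem is
then solved exactly.

Two difficulties have to be overcome. The first is that Theorem~\ref{T:reverse}
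follows from an entropy identity when no two normals to $K$ form an obtuse angle,
but not otherwise. We show that, for an arbitrary convex set, obtuse angles are
rare at small scales. The second is that Theorem~\ref{T:reverse}, if applied
to each level set separately, only yields the constant
$\frac12(2\pi)^{-1/4}\approx0.3158$. To reach $\kappa$ we use a constraint that
links different levels, and this makes the one-dimensional problem nonlocal.

Section~\ref{S:poly} contains background material, and Section~\ref{S:main} the
dimension-free statements behind Theorems~\ref{T:convex} and~\ref{T:facets}. The two
difficulties are dealt with in Sections~\ref{S:half} and~\ref{S:one},
respectively. The proofs are completed in Section~\ref{S:proofs}.

\section{Polyhedra in Gauss space}\label{S:poly}

We drop the index from $\gamma_n$, and write $t^-=\max\{-t,0\}$. By $Z$ we denote
a standard Gaussian random variable, by $\varphi$ its density and by $\Phi$ its
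distribution function. The function
\begin{equation*}
 \lambda=\varphi/\Phi
\end{equation*}
is positive, decreasing and $1$-Lipschitz on $\R$. By Fubini's theorem,
\begin{equation}\label{lambda}
 \int_0^\infty\E\lambda(q+Z)\dd q=\int_\R\lambda(t)\Phi(t)\dd t=1 .
\end{equation}
If $I=\varphi\circ\Phi^{-1}$ is the Gaussian isoperimetric function, then
$\lambda(\Phi^{-1}(s))=I(s)/s$, and this function is integrable on $(0,1)$.

A \emph{polyhedron} is a set with nonempty interior of the form
\begin{equation*}
 K=\{x\in\rn:\ip{a_i}x\le h_i\text{ for }i=1,\dots,k\},
\end{equation*}
where $k\ge0$, the $a_i$ are distinct unit vectors, and $h_i\in\R$. We call the
$h_i$ the \emph{heights} of $K$. Redundant constraints are allowed. Set
\begin{equation*}
 F_i(K)=\{x\in K:\ip{a_i}x=h_i\}\qquad\text{and}\qquad
 \sigma_i(K)=\int_{F_i(K)}\varphi_n\dd\mathcal H^{n-1}.
\end{equation*}
Then $P(K)=\sum_i\sigma_i(K)$ and $\sigma_i(K)\le\varphi(h_i)$. Deleting some
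constraints does not decrease the $\sigma_i$ of the remaining ones. The measure
$\gamma(K)$ is a $C^1$ function of the heights, and
\begin{equation}\label{deriv}
 \frac{\partial\gamma(K)}{\partial h_i}=\sigma_i(K).
\end{equation}
It is also a log-concave function of the heights, since marginals of log-concave
functions are log-concave \cite{Pre}. As perimeter is lower semicontinuous under
convergence in measure, the supremum defining $\Gamma_n$ can be restricted to
polyhedra.

The following observation is due to Nazarov \cite{Naz}. Let $0<t\le\infty$. On the
prism $F_i(K)+(0,t)a_i$, the distance from $K$ is less than $t$ and its gradient
equals $a_i$. Thus these prisms are pairwise disjoint. Moreover,
\begin{equation}\label{prism}
 \gamma\bigl(F_i(K)+(0,t)a_i\bigr)=\sigma_i(K)\int_0^te^{-h_ir-r^2/2}\dd r .
\end{equation}
The choice $t=\infty$ yields
\begin{equation}\label{naz}
 \sum_i\sigma_i(K)\frac{\Phi(-h_i)}{\varphi(h_i)}\le1-\gamma(K).
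\end{equation}
The ratio $\Phi(-h)/\varphi(h)$ is decreasing, and is at least $1/(h+1)$ if
$h\ge0$. It is also at least $\lambda(h)$, because $\varphi(h)$ is the covariance of
$Z$ and $\chi_{\{Z>h\}}$, whence $\varphi(h)^2\le\Phi(h)\Phi(-h)$. Consequently,
\begin{equation}\label{naz2}
 \sum_{i:\,h_i\le R}\sigma_i(K)\le R+1\quad\text{for $R\ge0$,}
 \qquad\text{and}\qquad\sum_i\sigma_i(K)\lambda(h_i)\le1 .
\end{equation}

\section{Main results, continued}\label{S:main}

If all heights are large, the left-hand side of \eqref{naz} is close to
$\sum_i\sigma_i(K)/h_i$. Our basic inequality allows the right-hand side to be
replaced by the smaller quantity $J(\gamma(K))$.

\begin{theorem}[Reverse isoperimetric inequality]\label{T:reverse}
For every $\delta\in(0,1]$ and $\eps>0$ there exists $R_0=R_0(\delta,\eps)$ with
the following property. If $R\ge R_0$, and $K$ is a polyhedron, in any dimension,
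whose heights do not exceed $R$, then
\begin{equation}\label{reverse}
 \sum_i\frac{\sigma_i(K)}{\max\{h_i,\delta R\}}\le J(\gamma(K))+\eps .
\end{equation}
\end{theorem}

The constant $\kappa$ comes from the next statement, which does not involve the
dimension either. In the proof of Theorem~\ref{T:convex}, the weight $\omega$ will
be the limiting density of $|x|-\sqrt n$ under $\gamma_n$.

\begin{theorem}[Averages over dilations]\label{T:dil}
For every $M>0$,
\begin{equation}\label{dil}
 \limsup_{N\to\infty}\ \sup_K\ \frac1{\sqrt N}\int_{-M}^M\omega(w)\,
 P\Bigl(\bigl(1-\tfrac wN\bigr)K\Bigr)\dd w\le\kappa,
\end{equation}
where $N$ is a real parameter and $K$ ranges over all polyhedra in all dimensions.
\end{theorem}

Finally, Theorem~\ref{T:facets} implies that, asymptotically, no correlation
structure makes a Gaussian maximum more concentrated than independence does.

\begin{theorem}[Gaussian maxima]\label{T:max}
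Let $X_1,\dots,X_k$ be jointly Gaussian with unit variances, and with arbitrary
means and correlations. Then the density of $\max_iX_i$ is at most
$(e^{-1}+o(1))\sqrt{2\log k}$, and
\begin{equation*}
 \Var\Bigl(\max_iX_i\Bigr)\ge\frac{\pi^2-o(1)}{12\log k}
 \qquad\text{as $k\to\infty$,}
\end{equation*}
where the terms $o(1)$ depend only on $k$.
\end{theorem}

\begin{remark}
By classical extreme value theory, both constants in Theorem~\ref{T:max} are
attained by independent standard Gaussian variables.
\end{remark}

\section{Comparison with half-spaces and ensuing inequalities}\label{S:half}

With a polyhedron $K$ we associate the quantities
\begin{equation*}
 b(K)=\sum_i\sigma_i(K)a_i,\qquad
 \cA(K)=\sum_i\sigma_i(K)\lambda(h_i),\qquad
 \cB(K)=\sum_{i,j}\ip{a_i}{a_j}^-\sigma_i(K)\sigma_j(K).
\end{equation*}
The divergence theorem gives $b(K)=-\int_Kx\dd\gamma$, and \eqref{naz2} gives
$\cA(K)\le1$. The term $\cB(K)$ accounts for the pairs of normals that form an
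obtuse angle. The inequality below is an identity for half-spaces.

\begin{proposition}\label{P:half}
If $K$ is a polyhedron, then $\gamma(K)\cA(K)\le|b(K)|^2+\cB(K)$.
\end{proposition}

\begin{proof}
Fix $i$, and let $f(t)=1-\lambda(h_i)/\lambda(t)$. Then $0\le f(t)\le1$ for
$t\le h_i$, and $(f\varphi)'(t)=-(t+\lambda(h_i))\varphi(t)$. We apply the
divergence theorem on $K$ to the field $f(\ip{a_i}x)\varphi_n(x)a_i$, and get
\begin{equation*}
 \ip{a_i}{b(K)}-\lambda(h_i)\gamma(K)
 =\sum_j\ip{a_i}{a_j}\int_{F_j(K)}f(\ip{a_i}x)\varphi_n\dd\mathcal H^{n-1}
 \ge-\sum_j\ip{a_i}{a_j}^-\sigma_j(K).
\end{equation*}
Now multiply by $\sigma_i(K)$ and sum over $i$.
\end{proof}

Proposition~\ref{P:half} will be applied to random magnifications of $K$. Let $Y$
be a standard Gaussian vector in $\rn$ and, for $s\in(0,1)$, set
\begin{equation*}
 K^s=\frac{K-\sqrt{1-s^2}\,Y}s .
\end{equation*}
This polyhedron has normals $a_i$ and heights
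$h_i^s=(h_i-\sqrt{1-s^2}\ip{a_i}Y)/s$. Following the measure and the barycenter of
$K^s$ as $s$ varies is a well-known device in Gaussian analysis; see \cite{BGL,Eld}.

\begin{lemma}\label{L:local}
Let $K$ be a polyhedron. Then
\begin{equation}\label{entropy}
 J(\gamma(K))=\int_0^1\E\frac{|b(K^s)|^2}{\gamma(K^s)}\,\frac{\dd s}s .
\end{equation}
Moreover, for every $s\in(0,1)$, every $i$ and every Borel function $f\ge0$,
\begin{equation}\label{palm}
 \E\bigl[\sigma_i(K^s)f(h_i^s)\bigr]
 =s\,\sigma_i(K)\,\E f\bigl(sh_i+\sqrt{1-s^2}\,Z\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $u_\tau$ be the Ornstein--Uhlenbeck evolution of $\chi_K$ at time $\tau$. The
entropy of $\chi_K$ with respect to $\gamma$ is $J(\gamma(K))$. Thus de Bruijn's
identity \cite[Chapter 5]{BGL} reads
\begin{equation*}
 J(\gamma(K))=\int_0^\infty\int_{\rn}\frac{|\nabla u_\tau|^2}{u_\tau}\dd\gamma\dd\tau .
\end{equation*}
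If $s^2=1-e^{-2\tau}$, then $u_\tau(Y)=\gamma(K^s)$ and, by \eqref{deriv},
$\nabla u_\tau(Y)=-s^{-1}\sqrt{1-s^2}\,b(K^s)$. Since
$\mathrm d\tau=s(1-s^2)^{-1}\mathrm ds$, we obtain \eqref{entropy}.

Next, write $\rho=\sqrt{1-s^2}$. Then
$\sigma_i(K^s)=s^{1-n}\int_{F_i(K)}\varphi_n((x-\rho Y)/s)\dd\mathcal H^{n-1}(x)$, and
\begin{equation*}
 \varphi_n\Bigl(\frac{x-\rho y}s\Bigr)\varphi_n(y)
 =\varphi_n(x)\varphi_n\Bigl(\frac{y-\rho x}s\Bigr).
\end{equation*}
Integrate first in $y$, and substitute $y=\rho x-sz$. For $x\in F_i(K)$, this turns
$h_i^s$ into $sh_i+\rho\ip{a_i}z$, and \eqref{palm} follows.
\end{proof}

We now show that obtuse angles are rare at small scales. The statement is
reminiscent of Talagrand's positivity principle for spin glasses \cite{Tal}. The
proof uses Gaussian interpolation and the fact that the product of two convex
Hessians has nonnegative trace, as in Hu's correlation inequality for convex
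functions \cite{Hu}. For $\rho\in[0,1]$, let $(X,X_\rho)$ be a jointly Gaussian pair
of standard Gaussian vectors in $\rn$, whose cross-covariance matrix is $\rho$ times
the identity.

\begin{proposition}\label{P:pos}
Let $K\subset\rn$ be convex and let $\psi=\dist(\cdot,K)$. Let $j\ge2$ be an integer
and let $0<s\le(2j^4)^{-j}$. Then
\begin{equation}\label{pos}
 \E\Bigl[\ip{\nabla\psi(X)}{\nabla\psi(X_{1-s^2})}^-\,\chi_{\{\psi(X)\le s\}}\Bigr]
 \le\frac{18}j .
\end{equation}
\end{proposition}

\begin{proof}
The function $\psi$ is nonnegative, convex and $1$-Lipschitz, and
$|\nabla\psi|\in\{0,1\}$ a.e. The intervals $(\ell,2j^4\ell]$ with
$\ell=s(2j^4)^i$, $i=0,\dots,j-1$, are disjoint. Hence one of these values of
$\ell$ satisfies $\Prob(\ell<\psi(X)\le2j^4\ell)\le1/j$. Set
\begin{equation*}
 d=j\ell,\qquad t=j^2\ell,\qquad L=j^4\ell ,
\end{equation*}
so that $s\le t\le1$. Define $\zeta=\max\{1-\psi/L,0\}$ and
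\begin{equation*}
 \Delta(x,y)=\psi\bigl(y-d\,\nabla\psi(x)\bigr)-\psi(y),\qquad
 G(\rho)=\E\bigl[\zeta(X)\Delta(X,X_\rho)\bigr].
\end{equation*}
Note that $|\Delta|\le d$. We shall use the Gaussian interpolation formula
\begin{equation}\label{interp}
 \frac{\mathrm d}{\mathrm d\rho}\E H(X,X_\rho)
 =\E\sum_{i=1}^n\frac{\partial^2H}{\partial x_i\partial y_i}(X,X_\rho),
\end{equation}
which holds for smooth $H$ with derivatives of polynomial growth.

\smallskip\noindent\emph{Step 1: an exceptional event.}
Formula \eqref{interp}, applied to $\psi(x)\psi(y)$ after mollification, gives
$\E|\psi(X)-\psi(X_\rho)|^2\le2(1-\rho)$. Therefore the event
$U_\rho=\{\psi(X)\le L,\ \psi(X_\rho)>\ell\}$ satisfies
\begin{equation}\label{bad}
 \Prob(U_\rho)\le\Prob\bigl(\ell<\psi(X_\rho)\le2L\bigr)+\frac{2t^2}{L^2}
 \le\frac1j+\frac2{j^4}\le\frac2j\qquad\text{for $\rho\ge1-t^2$.}
\end{equation}

\smallskip\noindent\emph{Step 2: $G$ is almost non-increasing.}
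Replace $\psi$ and $\zeta$ by their mollifications. For
$H(x,y)=\zeta(x)\Delta(x,y)$, the sum in \eqref{interp} equals
\begin{equation*}
 \bigl\langle\nabla\zeta(x),\nabla\psi(y-d\nabla\psi(x))-\nabla\psi(y)\bigr\rangle
 -d\,\zeta(x)\tr\bigl[\nabla^2\psi(y-d\nabla\psi(x))\,\nabla^2\psi(x)\bigr].
\end{equation*}
The first term is at most $2/L$, and the trace is nonnegative. Integrate in $\rho$,
and remove the mollification by dominated convergence. This gives
\begin{equation}\label{G1}
 G(1-s^2)\le G(1-t^2)+\frac{2t^2}L=G(1-t^2)+\frac{2d}j .
\end{equation}

\smallskip\noindent\emph{Step 3: a bound at the coarse scale.}
Let $\rho=1-t^2$. Condition on $X$. If $\nabla\psi(X)=0$, then $\Delta=0$.
Otherwise $a=\nabla\psi(X)$ is a unit vector, and we also condition on the component
$y$ of $X_\rho$ orthogonal to $a$. Then $X_\rho=y+\xi a$, where $\xi$ is Gaussian
with variance $1-\rho^2\ge t^2$. By the convexity of $\psi$, the function
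$f(r)=\min\{\psi(y+ra),2d\}$ has total variation at most $4d$. Hence
$\int_\R|f(r-d)-f(r)|\dd r\le4d^2$. If $\psi(X_\rho)\le\ell$, then
$\Delta(X,X_\rho)=f(\xi-d)-f(\xi)$. Since the density of $\xi$ is at most $1/(2t)$,
we infer from \eqref{bad} that
\begin{equation}\label{G2}
 G(1-t^2)\le\frac{2d^2}t+d\,\Prob(U_\rho)\le\frac{4d}j .
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
By convexity, $\Delta(x,y)\ge-d\ip{\nabla\psi(x)}{\nabla\psi(y)}$. As $\psi\ge0$,
also $\Delta(x,y)^-\le\min\{d,\psi(y)\}$. Thus
\begin{equation*}
 d\,\ip{\nabla\psi(x)}{\nabla\psi(y)}^-\le\Delta(x,y)+\min\{d,\psi(y)\}.
\end{equation*}
Let $\rho=1-s^2$. From \eqref{bad}, \eqref{G1} and \eqref{G2} we deduce that
\begin{equation*}
 \E\bigl[\zeta(X)\ip{\nabla\psi(X)}{\nabla\psi(X_\rho)}^-\bigr]
 \le\frac{G(\rho)}d+\frac\ell d+\Prob(U_\rho)\le\frac9j .
\end{equation*}
This implies \eqref{pos}, since $\zeta\ge\frac12$ on $\{\psi\le s\}$.
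\end{proof}

The form in which Proposition~\ref{P:pos} will be used is the following.

\begin{lemma}\label{L:obtuse}
Let $C>0$. Then $\E\min\{1,\cB(K^s)\}\to0$ as $s\to0^+$, uniformly over all
polyhedra $K$, in all dimensions, whose heights do not exceed $C/s$.
\end{lemma}

\begin{proof}
Fix $D>0$. Let $S=P(K^s)$, and let $S_D$ be the sum of those $\sigma_i(K^s)$ for
which $h_i^s>D$. By \eqref{palm} and \eqref{naz2},
\begin{equation*}
 \E S\le C+1\qquad\text{and}\qquad\E S_D\le(C+1)\,\Prob(|Z|>D-C).
\end{equation*}
Let $\cB_D$ be the part of the sum defining $\cB(K^s)$ in which $h_i^s\le D$ and
$h_j^s\le D$. Then $\cB(K^s)\le\cB_D+2SS_D$. Since $\min\{1,r\}\le\sqrt r$ for
$r\ge0$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{split}
 \E\min\{1,\cB(K^s)\}\le\E\cB_D+(C+1)\sqrt{2\,\Prob(|Z|>D-C)} .
\end{equation}
Let $V,V'$ be standard Gaussian vectors, independent of each other and of $Y$. Set
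$X=\sqrt{1-s^2}\,Y+sV$ and $X'=\sqrt{1-s^2}\,Y+sV'$. The pair $(X,X')$ has the law of
$(X,X_{1-s^2})$. Let $\Pi_i=F_i(K)+(0,s)a_i$. Formula \eqref{prism}, applied to $K^s$
with $t=1$, shows that
\begin{equation*}
 \sigma_i(K^s)\le e^{D+1/2}\,\Prob(X\in\Pi_i\mid Y)\qquad\text{if $h_i^s\le D$.}
\end{equation*}
Given $Y$, the vectors $X$ and $X'$ are independent and equally distributed.
Hence, with $\psi=\dist(\cdot,K)$,
\begin{align*}
 \E\cB_D&\le e^{2D+1}\sum_{i,j}\ip{a_i}{a_j}^-\,\Prob(X\in\Pi_i,\ X'\in\Pi_j)\\
 &\le e^{2D+1}\,\E\Bigl[\ip{\nabla\psi(X)}{\nabla\psi(X')}^-\chi_{\{\psi(X)\le s\}}\Bigr].
\end{align*}
By Proposition~\ref{P:pos}, the last expression tends to $0$ as $s\to0^+$, uniformly in
$K$. It remains to let $s\to0^+$, and then $D\to\infty$, in \eqref{split}.
\end{proof}

\section{The one-dimensional problem}\label{S:one}

Given a non-decreasing Lipschitz function $v$ on a compact interval $[z_0,z_1]$, set
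\begin{equation*}
 m_v(z)=\inf_{z_0\le y<z}\frac{v(z)-v(y)}{z-y}\qquad\text{for $z\in(z_0,z_1]$.}
\end{equation*}
Thus $m_v(z)$ is the largest slope of a line through $(z,v(z))$ that stays above $v$
on $[z_0,z]$. If $v$ is concave, then $m_v=v'$ a.e. This section is devoted to the
following inequality.

\begin{proposition}\label{P:one}
For every function $v$ as above,
\begin{equation*}
 \int_{z_0}^{z_1}g(z)\sqrt{m_v(z)}\,\omega(v(z))\dd z\le\kappa .
\end{equation*}
\end{proposition}

We pass first from arbitrary functions to concave ones, and then from concave
functions to affine ones. Write $E_v=m_ve^{-2v^2}$, so that
$\sqrt{m_v}\,\omega(v)=\sqrt{E_v/\pi}$.

\begin{lemma}\label{L:concave}
For every function $v$ as above, there exists a concave non-decreasing Lipschitz
function $f$ on $[z_0,z_1]$ such that $E_f\ge E_v$ on $(z_0,z_1]$.
\end{lemma}

\begin{proof}
Let $C$ be the Lipschitz constant of $v$. Let $\mathcal S$ be the set of all
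non-decreasing $C$-Lipschitz functions $f$ such that $f(z_0)=v(z_0)$ and
$E_f\ge E_v$ on $(z_0,z_1]$. For each $z$, the map $f\mapsto E_f(z)$ is bounded by $C$
and upper semicontinuous under uniform convergence. Hence $\mathcal S$ is compact
and, by Fatou's lemma, some $f\in\mathcal S$ maximizes $\int_{z_0}^{z_1}E_f\dd z$. We
show that $f$ is concave.

For $a\in\R$, let $\vartheta(a)=\frac12(a+\sqrt{a^2+1})$. Then $\vartheta(a)>a$, and
\begin{equation}\label{uni}
 t\mapsto(t-a)e^{-2t^2}\ \text{ increases strictly on $[a,\vartheta(a)]$ and
 decreases strictly on $[\vartheta(a),\infty)$.}
\end{equation}
Let $z_0\le p<q\le z_1$, and let $L$ be an affine function such that $L\ge f$ on
$[z_0,q]$, with equality at $p$ and $q$. We claim that:
\begin{enumerate}
\item[(i)] if $f<L$ on $(p,q)$, then $f(q)>\vartheta(f(p))$;
\item[(ii)] if $f(q)\ge\vartheta(f(p))$, then $f\le L$ on $[z_0,z_1]$.
\end{enumerate}
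Both assertions rely on the relations
\begin{equation}\label{pivot}
 E_f(z)\le\frac{f(z)-f(p)}{z-p}\,e^{-2f(z)^2}\qquad\text{and}\qquad
 L'e^{-2L(z)^2}=\frac{L(z)-f(p)}{z-p}\,e^{-2L(z)^2}\qquad\text{for $z>p$.}
\end{equation}

Suppose that (i) fails. Let $\tilde f=L$ on $[p,q]$ and $\tilde f=f$ elsewhere. For
$z\in(p,q)$ we have $m_{\tilde f}(z)=L'$ and $f(p)\le f(z)<L(z)\le\vartheta(f(p))$.
Hence $E_{\tilde f}(z)>E_f(z)$, by \eqref{uni} and \eqref{pivot}. For $z\ge q$ we have
$m_{\tilde f}(z)\ge m_f(z)$, since a line lying above $f$ at $p$ and $q$ lies above $L$ on
$[p,q]$. For $z\le p$ nothing changes. Thus $\tilde f\in\mathcal S$, and the
maximality of $f$ is contradicted.

Suppose that (ii) fails, and let $\tilde f=\min\{f,L\}$. If $f(z)\le L(z)$, then
$\tilde f(z)=f(z)$ and $m_{\tilde f}(z)\ge m_f(z)$. If $f(z)>L(z)$, then $z>q$,
$m_{\tilde f}(z)\ge L'$, and $f(z)>L(z)\ge\vartheta(f(p))$. Hence
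$E_{\tilde f}(z)>E_f(z)$, by \eqref{uni} and \eqref{pivot}. The latter case occurs on a
set of positive measure, which is again a contradiction.

Now let $q$ be the largest number such that $f$ is concave on $[z_0,q]$, and assume
that $q<z_1$. For large $j$, the function $f$ differs from its least concave majorant
on $[z_0,q+1/j]$. Let $(p_j,q_j)$ be a component of the set where they differ, and
let $L_j$ be the affine function that agrees with the majorant there. Since $f$ is
concave on $[z_0,q]$, we have $q<q_j\le q+1/j$. By (i), $f(q_j)>\vartheta(f(p_j))$.

Along a subsequence, $p_j\to p$ and $L_j\to L$. Then $f(q)\ge\vartheta(f(p))>f(p)$, so
that $p<q$. Moreover, $L\ge f$ on $[z_0,q]$, with equality at $p$ and $q$. By (ii),
$f\le L$ everywhere. In particular, $L_j\le L$ at $p_j$ and $q_j$. For large $j$ we have
$p_j<q<q_j$, and therefore $f(q)<L_j(q)\le L(q)=f(q)$. This is absurd, so $q=z_1$.
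\end{proof}

The next proof is based on matching sign changes, in the spirit of Karlin and
Novikoff \cite{KN}.

\begin{lemma}\label{L:affine}
If $v$ is concave, non-decreasing and Lipschitz on $\R$, then
$\int_\R g\sqrt{v'}\,\omega(v)\dd z\le\kappa$.
\end{lemma}

\begin{proof}
On replacing $v(z)$ by $v(z)+\eps z$ and using Fatou's lemma, we may assume that
$m_0\le v'\le m_1$ a.e., where $0<m_0\le m_1<\infty$. For $m\in[m_0,m_1]$, set
$e_m(z)=(e^z-1)/(2m)$. Let $\mathcal L(m)$ be the set of all affine functions $L$ that
lie between $v$ and $e_m$, in the sense that
\begin{equation}\label{between}
 (v-L)(L-e_m)\ge0\qquad\text{on $\R$.}
\end{equation}

The function $v-e_m$ is concave and tends to $-\infty$ at $\pm\infty$. If it is positive
somewhere, then it has two zeros, and the line through the two common points of the
graphs belongs to $\mathcal L(m)$. Otherwise, a line separating the two graphs belongs
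to $\mathcal L(m)$. Thus $\mathcal L(m)$ is nonempty, and it is clearly convex.

If $L\in\mathcal L(m)$, then $|L(0)|\le|v(0)|$. Also, $L\ge v$ near $\pm\infty$, whence
$L'\in[m_0,m_1]$. Therefore $m\mapsto\{L':L\in\mathcal L(m)\}$ is a set-valued map of
$[m_0,m_1]$ into itself, with nonempty convex values and closed graph. By Kakutani's
fixed point theorem, there exist $m$ and $c$ such that $L(z)=mz+c$ belongs to
$\mathcal L(m)$.

With this choice of $L$, define
\begin{equation*}
 \Psi(t)=\int_{-\infty}^t\omega(r)^2\dd r,\qquad D=\Psi\circ v-\Psi\circ L,\qquad
 H=\frac g{\sqrt m\,\omega(L)} .
\end{equation*}
Then $H'/H=1-e^z+2mL=2m(L-e_m)$. Hence $H'D\ge0$, by \eqref{between}. Moreover,
\begin{equation*}
 g\sqrt{v'}\,\omega(v)=H\sqrt{(\Psi\circ L)'(\Psi\circ v)'}
 \le H(\Psi\circ L)'+\tfrac12HD'=\sqrt m\,g\,\omega(L)+\tfrac12HD' .
\end{equation*}
Integrating by parts and recalling \eqref{kappa}, we find that, for $S>0$,
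\begin{equation*}
 \int_{-S}^Sg\sqrt{v'}\,\omega(v)\dd z
 \le\kappa+\tfrac12H(S)\Psi(\infty)+\tfrac12H(-S)\Psi(L(-S)).
\end{equation*}
Plainly $H(S)\to0$ as $S\to\infty$. Since $\Psi(t)\le\omega(t)$ for $t\le0$, the last
term is eventually at most $g(-S)/(2\sqrt m)$, and so it tends to $0$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:one}]
Replace $v$ by the function $f$ of Lemma~\ref{L:concave}. Extend $f$ to $\R$ by its
one-sided tangents at $z_0$ and $z_1$, and apply Lemma~\ref{L:affine}.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:reverse}]
Fix $T>1/\delta$ and $\eta,\beta\in(0,1)$. We let $R\to\infty$. All terms $o(1)$ are
uniform in $K$, in the dimension, and in the parameters $r\in[0,\eta]$ and
$\theta\in[1/T,T]$ used below.

Let $K_r$ be the polyhedron with normals $a_i$ and heights $h_i+r/R$. By \eqref{naz2},
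$P(K_r)\le2R$ if $R\ge2$. Also, $F_i(K)+\frac rRa_i\subset F_i(K_r)$. Hence, by
\eqref{deriv} and since $h_i\le R$,
\begin{equation}\label{parallel}
 0\le\gamma(K_r)-\gamma(K)\le2\eta\qquad\text{and}\qquad
 \sigma_i(K_r)\ge e^{-2\eta}\sigma_i(K).
\end{equation}
Set $s=\theta/R$, and denote by $u$, $b$, $\cA$, $\cB$ the values of $\gamma$, $b$, $\cA$,
$\cB$ at the random polyhedron $(K_r)^s$. Proposition~\ref{P:half} and the bound
$\cA\le1$ give
\begin{equation}\label{three}
 \cA\le\frac{|b|^2}u+\frac1\beta\min\{1,\cB\}+\cA\,\chi_{\{u\le\beta\}} .
\end{equation}
We take expectations in \eqref{three}, integrate against $\mathrm d\theta/\theta$ over
$[1/T,T]$, and average over $r\in[0,\eta]$.

Consider the right-hand side. By \eqref{entropy}, its first term contributes at most
$\max_rJ(\gamma(K_r))$. By Lemma~\ref{L:obtuse}, with $C=2T$, the second one
contributes $o(1)$. As for the third one, every height of $(K_r)^s$ is at least
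$\Phi^{-1}(u)$, and has derivative $1/\theta$ with respect to $r$. Thus, by
\eqref{deriv},
\begin{equation*}
 \cA\le\frac{I(u)}u\,P\bigl((K_r)^s\bigr)=\theta\,\frac{I(u)}u\,\frac{\partial u}{\partial r},
 \qquad\text{whence}\qquad
 \int_0^\eta\cA\,\chi_{\{u\le\beta\}}\dd r\le\theta\int_0^\beta\frac{I(t)}t\dd t .
\end{equation*}

Consider next the left-hand side. Let $\tau_i=\max\{h_i/R,\delta\}\in[\delta,1]$. Since
$\lambda$ is decreasing and $1$-Lipschitz, \eqref{palm} and \eqref{parallel} yield
\begin{equation*}
 \frac{\E\cA}\theta
 =\frac1R\sum_i\sigma_i(K_r)\,
 \E\lambda\Bigl(\frac\theta R\Bigl(h_i+\frac rR\Bigr)+\sqrt{1-s^2}\,Z\Bigr)
 \ge\frac{e^{-2\eta}}R\sum_i\sigma_i(K)\,\E\lambda(\theta\tau_i+Z)-o(1).
\end{equation*}
Moreover,
\begin{equation*}
 \int_{1/T}^T\E\lambda(\theta\tau_i+Z)\dd\theta\ge\frac{c_T}{\tau_i},
 \qquad\text{where}\qquad c_T=\int_{1/T}^{\delta T}\E\lambda(q+Z)\dd q .
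\end{equation*}
Altogether,
\begin{equation*}
 e^{-2\eta}c_T\sum_i\frac{\sigma_i(K)}{\max\{h_i,\delta R\}}
 \le\max_{0\le r\le\eta}J(\gamma(K_r))+\frac T\eta\int_0^\beta\frac{I(t)}t\dd t+o(1).
\end{equation*}
By \eqref{lambda}, $c_T\to1$ as $T\to\infty$. In view of \eqref{parallel} and of the
uniform continuity of $J$, inequality \eqref{reverse} follows on choosing, in this
order, $T$ large, $\eta$ small, $\beta$ small and $R_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dil}]
Fix $A>1$, let $N\ge2M$, and write $\varrho=1-w/N$. Thus $\varrho\in[\frac12,2]$ for
$|w|\le M$.

\smallskip\noindent\emph{Step 1: reduction to comparable heights.}
Let $K'$ be obtained from $K$ by deleting the constraints with $h_i<\sqrt N/A$. By
\eqref{naz2},
\begin{equation*}
 P(\varrho K)\le P(\varrho K')+\frac{2\sqrt N}A+1 .
\end{equation*}
Let $K''$ be obtained from $K'$ by deleting the constraints with $h_i>A\sqrt N$. By
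\eqref{deriv}, we have
$-\frac{\mathrm d}{\mathrm dw}\gamma(\varrho K')=\frac1N\sum_ih_i\sigma_i(\varrho K')$, and
all these heights are positive. Hence
\begin{equation*}
 P(\varrho K')\le P(\varrho K'')-\frac{\sqrt N}A\,\frac{\mathrm d}{\mathrm dw}\gamma(\varrho K').
\end{equation*}
Since $\omega\le1$ and $\int_\R\omega\dd w=1$, replacing $K$ by $K''$ lowers the normalized
integral in \eqref{dil} by at most $3/A+1/\sqrt N$. As $A$ is arbitrary, it suffices to
prove \eqref{dil} for polyhedra with
\begin{equation*}
 h_i=\alpha_i\sqrt N,\qquad\text{where $\alpha_i\in[1/A,A]$.}
\end{equation*}
Take a sequence of such polyhedra $K=K_N$, with $N\to\infty$, along which the normalized
integral converges to a limit $Q\in[0,\infty]$. We must show that $Q\le\kappa$.

\smallskip\noindent\emph{Step 2: a function of two variables.}
For $(r,w)\in\R^2$, let $K(r,w)$ be the set with normals $a_i$ and heights
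$h_i(1-w/N)-r/h_i$. The function $\mu_N(r,w)=\gamma(K(r,w))$ is log-concave. If $(r,w)$
lies in a fixed compact set and $N$ is large, then $K(r,w)$ is a polyhedron and, with
$\sigma_i=\sigma_i(K(r,w))$,
\begin{equation*}
 -\partial_r\mu_N=\frac1{\sqrt N}\sum_i\frac{\sigma_i}{\alpha_i},\qquad
 -\partial_w\mu_N=\frac1{\sqrt N}\sum_i\alpha_i\sigma_i .
\end{equation*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
 \frac{P(\varrho K)}{\sqrt N}\le\sqrt{\partial_r\mu_N(0,w)\,\partial_w\mu_N(0,w)} .
\end{equation}
The heights of $K(r,w)$ equal $\alpha_i\sqrt N(1+O(1/N))$. Theorem~\ref{T:reverse},
with $R=2A\sqrt N$ and $\delta=1/(4A^2)$, therefore gives
\begin{equation}\label{diff}
 0\le-\partial_r\mu_N\le J(\mu_N)+o(1),\qquad
 0\le-\partial_w\mu_N\le A^2J(\mu_N)+o(1),
\end{equation}
locally uniformly in $\R^2$.

Along a subsequence, $\mu_N$ thus converges locally uniformly to a Lipschitz function
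$\mu$. On every line parallel to an axis, $\mu$ satisfies a.e.\ the corresponding
inequality in \eqref{diff}, without the error term. Since $1/J$ is not integrable near
$0$, nor near $1$, either $\mu\equiv0$, or $\mu\equiv1$, or $0<\mu<1$ everywhere. In the
first two cases $Q=0$, by \eqref{CS} and \eqref{diff}. In the third one,
$\Lambda=-\log\mu$ is positive, convex and non-decreasing in each variable. Furthermore,
$\partial_r\log\Lambda\le1$, so that
\begin{equation}\label{sub}
 \Lambda(r,w)\le e^r\Lambda(0,w)\qquad\text{for $r\ge0$ and $w\in\R$.}
\end{equation}

\smallskip\noindent\emph{Step 3: a constraint linking two levels.}
Set $\Lambda_N=-\log\mu_N$ and $\Lambda_0(w)=\Lambda(0,w)$. Let $w$ be a point where
$\Lambda_0$ is differentiable. The vectors $\nabla\Lambda_N(0,w)$ are bounded. By
convexity, each of their limit points is a subgradient of $\Lambda$ at $(0,w)$, and
hence has the form $(\xi,\Lambda_0'(w))$.

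Let $w'<w$, and choose $r=\log\Lambda_0(w)-\log\Lambda_0(w')\ge0$. By \eqref{sub} and
the subgradient inequality,
\begin{equation*}
 \Lambda_0(w)\ge\Lambda(r,w')\ge\Lambda_0(w)+\xi r-\Lambda_0'(w)(w-w').
\end{equation*}
That is,
\begin{equation}\label{two}
 \xi\,\bigl(\log\Lambda_0(w)-\log\Lambda_0(w')\bigr)\le\Lambda_0'(w)(w-w')
 \qquad\text{for every $w'<w$.}
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Let $p(w)$ be the upper limit of the left-hand side of \eqref{CS}. By \eqref{diff}, that
expression is uniformly bounded for $|w|\le M$. Hence $Q\le\int_{-M}^M\omega p\dd w$, by
Fatou's lemma.

As $\Lambda_0$ is convex and non-decreasing, there exists $w_0\in[-M,M]$ such that
$\Lambda_0$ is constant on $[-M,w_0]$ and strictly increasing on $[w_0,M]$. By
\eqref{CS} and Step~3, $p=0$ on $(-M,w_0)$. We may thus assume that $w_0<M$. Fix
$w_1\in(w_0,M)$. The map $w\mapsto z=\log\Lambda_0(w)$ is bi-Lipschitz on $[w_1,M]$. Let
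$v\colon[z_0,z_1]\to[w_1,M]$ be its inverse. Up to changes of variables, $v$ is the
limit of the rearrangements of the Minkowski functionals of the $K_N$.

For $w\in(w_1,M)$, inequality \eqref{two} implies that $\xi\le\Lambda_0'(w)m_v(z)$.
Therefore, by \eqref{CS},
\begin{equation*}
 p(w)\le e^{-\Lambda_0(w)}\Lambda_0'(w)\sqrt{m_v(z)}\qquad\text{for a.e.\ $w\in(w_1,M)$.}
\end{equation*}
Since $e^{-\Lambda_0}\Lambda_0'\dd w=g(z)\dd z$, Proposition~\ref{P:one} yields
\begin{equation*}
 \int_{w_1}^M\omega p\dd w\le\int_{z_0}^{z_1}g\sqrt{m_v}\,\omega(v)\dd z\le\kappa .
\end{equation*}
Letting $w_1\to w_0^+$ shows that $Q\le\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:convex}]
\emph{Upper bound.} Let $K\subset\rn$ be a polyhedron, and fix $\eps\in(0,\frac14)$ and
$M>0$. The terms $o(1)$ refer to $n\to\infty$, and are uniform in $K$. Let $t$ be
uniformly distributed on $(\eps,2\eps)$ and independent of $Y$, and set
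$y=\sqrt{1-t}\,Y$. By \eqref{palm}, with $f=1$,
\begin{equation}\label{avg}
 P(K)=\E\Bigl[\frac1{\sqrt t}\,P\Bigl(\frac{K-y}{\sqrt t}\Bigr)\Bigr].
\end{equation}
We shall condition on $y$, so that only a random dilation is left.

Let $\tau=1-|y|^2/n$. The vector $y$ is determined by $\tau$ and by $Y/|Y|$, and the
latter is independent of $(t,\tau)$. If $f_n$ denotes the density of $|Y|^2/n$, then
$(t,\tau)$ has density
\begin{equation*}
 \frac{\chi_{(\eps,2\eps)}(t)}{\eps(1-t)}\,f_n\Bigl(\frac{1-\tau}{1-t}\Bigr).
\end{equation*}
When $\tau\in(\eps,2\eps)$, define $N$ and $w$ by
\begin{equation*}
 N=\frac{\tau\sqrt n}{1-\tau}\qquad\text{and}\qquad1-\frac wN=\sqrt{\frac\tau t},
\end{equation*}
and consider the event $\Omega=\{\tau\in(\eps,2\eps),\ |w|\le M\}$. Uniformly on $\Omega$,
\begin{equation*}
 t=\tau+o(1),\qquad\frac{1-\tau}{1-t}=1+\frac{2w+o(1)}{\sqrt n},\qquad
 \frac1{1-t}\frac{\partial t}{\partial w}=\frac{2+o(1)}{\sqrt n}.
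\end{equation*}
By Stirling's formula, $\frac2{\sqrt n}f_n(1+\frac{2w}{\sqrt n})\to\omega(w)$ locally
uniformly. Hence the density of $(\tau,w)$ on $(\eps,2\eps)\times[-M,M]$ equals
$\eps^{-1}\chi_{(\eps,2\eps)}(t)\,\omega(w)(1+o(1))$. In particular,
$\Prob(\Omega)\to\int_{-M}^M\omega\dd w$.

Now $(K-y)/\sqrt t=(1-w/N)(K-y)/\sqrt\tau$. We apply Theorem~\ref{T:dil} to the
polyhedron $(K-y)/\sqrt\tau$, for each fixed $y$. This shows that the contribution of
$\Omega$ to \eqref{avg} is at most
\begin{equation*}
 \frac{\kappa+o(1)}\eps\int_\eps^{2\eps}\sqrt{\frac N\tau}\dd\tau
 \le\frac{\kappa+o(1)}{\sqrt{1-2\eps}}\,n^{1/4}.
\end{equation*}
Outside $\Omega$ we use \eqref{ball}. Consequently,
\begin{equation*}
 \limsup_{n\to\infty}\frac{\Gamma_n}{n^{1/4}}
 \le\frac\kappa{\sqrt{1-2\eps}}+\frac4{\sqrt\eps}\int_{|w|>M}\omega\dd w .
\end{equation*}
The upper bound follows on letting $M\to\infty$ and then $\eps\to0^+$.

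\smallskip\noindent\emph{Lower bound.} This is Nazarov's construction \cite{Naz}; see
also \cite{NP,IX}. We include the computation to show that it produces exactly the
constant \eqref{kappa}. Fix $\alpha>0$ and $c\in\R$. Let $h=\alpha n^{1/4}$, and choose
integers $k=k_n$ such that $2k\varphi(h)/h\to e^{c+\alpha^4/4}$. Let $a_1,\dots,a_k$ be
independent and uniformly distributed on the unit sphere. Define the symmetric set
\begin{equation*}
 K=\{x\in\rn:|\ip{a_i}x|\le h\text{ for }i=1,\dots,k\}.
\end{equation*}
Let $q(r)=\Prob(\ip{a_1}x>h)$, where $|x|=r$. Then
\begin{equation}\label{EP}
 \E P(K)=2k\varphi(h)\,\E\bigl(1-2q(\sqrt n+W_n)\bigr)^{k-1},
\end{equation}
where $W_n=\sqrt{h^2+|V|^2}-\sqrt n$ and $V$ is a standard Gaussian vector in
$\R^{n-1}$. By the central limit theorem, $W_n$ converges in law to a variable with
density $\omega(w-\alpha^2/2)=\omega(w)e^{\alpha^2w-\alpha^4/4}$.

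The first coordinate of $a_1$ has density $c_n(1-t^2)^{(n-3)/2}$, where
$c_n\sim\sqrt{n/(2\pi)}$. Let $\tau=h/(\sqrt n+w)$. Then $n\tau^2=h^2-2\alpha^2w+o(1)$ and
$n\tau^4\to\alpha^4$. Hence, locally uniformly in $w$,
\begin{equation*}
 q(\sqrt n+w)\le\frac{c_n}\tau\int_\tau^1t(1-t^2)^{\frac{n-3}2}\dd t
 =\frac{c_n(1-\tau^2)^{\frac{n-1}2}}{(n-1)\tau}
 =(1+o(1))\frac{\varphi(h)}he^{\alpha^2w-\alpha^4/4}.
\end{equation*}
Inserting this estimate into \eqref{EP} gives
\begin{equation*}
 \liminf_{n\to\infty}\frac{\E P(K)}{n^{1/4}}
 \ge\alpha\int_\R\omega(w)\,g(\alpha^2w+c)\dd w
 =\frac1\alpha\int_\R g(z)\,\omega\Bigl(\frac{z-c}{\alpha^2}\Bigr)\dd z .
\end{equation*}
The supremum of the last expression over $\alpha$ and $c$ is $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:facets}]
Let $R=\sqrt{2\log k}$, and let $K'$ be obtained from $K$ by deleting the constraints
with $h_i>R$. Then
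\begin{equation*}
 P(K)\le P(K')+k\varphi(R)\le P(K')+1\qquad\text{and}\qquad
 0\le\gamma(K')-\gamma(K)\le k\Phi(-R)\le\frac1R .
\end{equation*}
Theorem~\ref{T:reverse}, with $\delta=1$, gives $P(K')\le R(J(\gamma(K'))+o(1))$. Since
$J$ is uniformly continuous, \eqref{facets} follows for large $k$. The remaining values
of $k$ are covered by \eqref{naz2}.

To prove sharpness, fix $s\in(0,1)$ and let $K=(-\infty,h]^k\subset\R^k$, where
$\Phi(h)^k=s$. As $k\to\infty$, we have $k\Phi(-h)\to\log\frac1s$, $h\sim\sqrt{2\log k}$ and
$\lambda(h)\sim h\Phi(-h)$. Thus $P(K)=sk\lambda(h)\sim\sqrt{2\log k}\,J(s)$. The last
assertion follows, because $\max J=e^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:max}]
Write $X_i=\E X_i+\ip{a_i}Y$, with unit vectors $a_i$. Among indices with the same
$a_i$, retain only one with the largest mean. The distribution function of the maximum is
$F(t)=\gamma(K_t)$, where $K_t$ has normals $a_i$ and heights $t-\E X_i$. The function $F$
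is absolutely continuous. Where it is positive, \eqref{deriv} and \eqref{facets} give
\begin{equation*}
 0<F'(t)=P(K_t)\le\sqrt{2\log k}\,\bigl(J(F(t))+\eps_k\bigr).
\end{equation*}
This proves the bound for the density. It also shows that
\begin{equation*}
 \Var\Bigl(\max_iX_i\Bigr)
 =\frac12\int_0^1\!\!\int_0^1\bigl(F^{-1}(s)-F^{-1}(r)\bigr)^2\dd r\dd s
 \ge\frac1{4\log k}\int_0^1\!\!\int_0^1
 \Bigl(\int_r^s\frac{\mathrm du}{J(u)+\eps_k}\Bigr)^2\dd r\dd s .
\end{equation*}
The function $1/J$ is the derivative of $-\log\log\frac1u$. The latter is the quantile
function of the Gumbel distribution, whose variance is $\pi^2/6$. By Fatou's lemma, the
lower limit of the last double integral is therefore at least $\pi^2/3$.
\end{proof}

\end{document}
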